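\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\Co}{\mathcal{C}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\mf}{\mathfrak}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\on}{\operatorname}
\newcommand{\Ad}{\on{Ad}}
\newcommand{\ad}{\on{ad}}
\newcommand{\Rad}{\on{Rad}}
\newcommand{\Mod}{\on{Mod}}
\newcommand{\Hp}{H^1_{\mathrm{par}}}
\newcommand{\Mo}{M^\circ}
\newcommand{\eps}{\varepsilon}
\newcommand{\kk}{\langle\kappa\rangle}
\newcommand{\dd}{\partial\bar\partial}

\begin{document}

\title{Ergodicity for products of twisted conjugacy classes}
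\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a compact, simply connected Lie group. Up to conjugation, the solutions of $g_1\cdots g_r=e$ with $g_i$ in prescribed conjugacy classes form a compact symplectic space, on which the pure braid group acts. We prove that this action is ergodic as soon as four of the classes are regular. We also prove Goldman's ergodicity conjecture for all regular boundary conditions on every surface with boundary and negative Euler characteristic, the pair of pants excepted. The classes may be twisted by a diagram involution. The main tool is the area of an invariant hypersurface, viewed as a function on Teichm\"uller space.
\end{abstract}
\maketitle

\section{Introduction}

Let $\Co_1,\dots,\Co_r$ be conjugacy classes in a compact, simply connected Lie group $G$. The multiplicative Horn problem concerns the space
\begin{equation}\label{eq:horn}
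M=\{(g_1,\dots,g_r)\in\Co_1\times\dots\times\Co_r\mid g_1\cdots g_r=e\}/G.
\end{equation}
If classes are labeled by points of the Weyl alcove, then $M$ is non-empty exactly over a convex polytope \cite{MW}. Its inequalities were found by Agnihotri--Woodward \cite{AW}, Belkale \cite{Be} and Teleman--Woodward \cite{TW}. Over each point of the polytope, $M$ is connected. Meinrenken \cite{Me} extended both convexity and connectedness to twisted conjugacy classes, and to twisted moduli spaces of flat connections on surfaces.

Connectedness says that any solution can be deformed into any other. There is also an algebraic way of making new solutions from old ones, by the braid moves
\[(g_i,g_{i+1})\mapsto(g_ig_{i+1}g_i^{-1},g_i).\]
Pure braids preserve $M$ and its Liouville measure. One would like to know whether they spread a typical solution over all of $M$.

This is the genus zero case of a problem of Goldman \cite{Go2}. He proved that the mapping class group of a surface acts ergodically on the moduli spaces of flat $\on{SU}(2)$-connections with prescribed boundary classes, and conjectured the same for other compact groups. Pickrell--Xia \cite{PX1,PX2} proved the conjecture in genus at least two. For the one-holed torus they obtained ergodicity for almost every boundary class, and Goldman--Lawton--Xia \cite{GLX} removed the exceptional set for $\on{SU}(3)$. These arguments in higher rank need a handle. As far as we know, the question has remained open for \eqref{eq:horn}, even for generic classes in $\on{SU}(n)$.

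A class is \emph{regular} if the centralizers of its elements are tori. For $\on{SU}(n)$ this means that the eigenvalues are distinct. An action on $M$ is \emph{weakly mixing} if the diagonal action on $M\times M$ is ergodic.

\begin{theorem}\label{th:horn}
Suppose that at least four of the classes $\Co_i$ are regular, and that the space \eqref{eq:horn} is non-empty. Then the action of the pure braid group on it is ergodic, and in fact weakly mixing. In particular, almost every orbit is dense.
\end{theorem}

There is no exceptional set of parameters, and boundary points of the polytope are allowed. Three regular classes do not suffice: if the others are central, the action is trivial, while $M$ usually has positive dimension.

Now let $\Sigma$ be a compact, connected, oriented surface of genus $h$ with $r\ge1$ boundary components and $\chi(\Sigma)<0$. Let $\kappa$ be a diagram automorphism of $G$ with $\kappa^2=1$; the case $\kappa=1$ is included. Fix a twist $\eps$ on $\Sigma$ with values in $\kk$, and a correspondingly twisted conjugacy class for each boundary component. These data define a twisted moduli space $M$ (Section \ref{sec:moduli}). The stabilizer $\Gamma$ of $\eps$ in the mapping class group acts on it.

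\begin{theorem}\label{th:main}
Suppose that $(h,r)\ne(0,3)$, that the boundary classes are regular, and that $M\neq\emptyset$. Then the action of $\Gamma$ on $M$ is weakly mixing. So is the action of every subgroup of $\Gamma$ containing a non-zero power of each Dehn twist.
\end{theorem}

We do not classify the singular boundary conditions for which ergodicity holds, and we do not treat twists of higher order, such as triality.

The proof has three steps. In Section \ref{sec:hyp} we show that if ergodicity fails, then a subgroup of finite index preserves a semialgebraic hypersurface in $M$. This starts from the passage from Dehn twists to Hamiltonian flows, due to Goldman \cite{Go2} and Goldman--Xia \cite{GX}.

Each complex structure on $\Sigma$ gives a metric on $M$, and hence an area $A$ of the hypersurface. In Section \ref{sec:area} we show that $A^{-2}$ is plurisuperharmonic on a quasi-projective variety, so that $A$ is constant. This forces the quadratic Hitchin Hamiltonians to have a common kernel along the hypersurface. The argument is modeled on the theorem of the fixed part of Griffiths, Deligne and Schmid, and on the use of Hodge norms in dynamics by Forni \cite{Fo} and Filip \cite{Fi}. Miyachi \cite{Mi} proved similar inequalities for extremal length. Landesman--Litt \cite{LL} used the kernel of the same pairing to study finite orbits of mapping class groups.

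Having a common kernel is a complex algebraic condition. If it holds along a real hypersurface, it holds everywhere. In Sections \ref{sec:erg} and \ref{sec:example} we rule this out by a positivity argument on real curves.

\section{Twisted moduli spaces}\label{sec:moduli}

\subsection{Definitions}
Put $K=G\rtimes\kk$. Fix a $K$-invariant inner product $\cdot$ on $\g$, and extend it complex bilinearly.

For $\nu\in\kk$, the $G$-orbits in $G\nu\subset K$ are the $\nu$-twisted conjugacy classes. Each contains $\exp(\xi)\nu$ for exactly one $\xi$ in the alcove $\mf A^{(\nu)}\subset\mf t^\nu$; see \cite[Section 2]{Me}. The stabilizer $G_\sigma$ of this element depends only on the open face $\sigma$ containing $\xi$. It is connected, because $G$ is simply connected. We have
\begin{equation}\label{eq:split}
\g_\sigma=\mf a_\sigma\oplus[\g_\sigma,\g_\sigma],
\end{equation}
where the center $\mf a_\sigma$ is the linear space parallel to $\sigma$. Let $A_\sigma=\exp\mf a_\sigma$. The class is regular if $\xi$ is an interior point, or equivalently if $\g_\sigma$ is abelian.

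Choose a base point on each boundary component of $\Sigma$. Let $\Pi$ be the resulting fundamental groupoid, with boundary loops $\lambda_1,\dots,\lambda_r$. A \emph{twist} is a homomorphism $\eps\colon\Pi\to\kk$. Represent the boundary classes by elements $c_i=\exp(\xi_i)\eps(\lambda_i)$, with $\xi_i$ in the appropriate alcove, and put
\[
Z=\{\rho\in\on{Hom}(\Pi,K)\mid \rho\text{ lifts }\eps,\ \rho(\lambda_i)=c_i\},\qquad
M=Z/(G_{c_1}\times\dots\times G_{c_r}).
\]
We assume $Z\ne\emptyset$. A point $\rho\in Z$ is a framed flat $K$-bundle, with adjoint bundle $\g_\rho$.

Let $\Mod(\Sigma)$ be the mapping class group relative to the boundary, and $\Gamma\subset\Mod(\Sigma)$ the stabilizer of $\eps$. It acts on $Z$ by polynomial maps. For $h=0$ and $\kappa=1$ we recover \eqref{eq:horn}, and $\Gamma$ induces the same transformations as the pure braid group.

\subsection{The principal stratum}
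For a flat Euclidean vector bundle $\VV$ on $\Sigma$, let $\Hp(\VV)$ be the image of $H^1(\Sigma,\partial\Sigma;\VV)$ in $H^1(\Sigma;\VV)$. The cup product is a symplectic form $\omega$ on this space.

The set $Z$ is a fiber of a twisted group-valued moment map, so it is connected by \cite[Theorem 1.2]{Me}. By the cross-section theorem \cite[Section 4]{Me}, $M$ is an ordinary symplectic quotient, and the results of Sjamaar--Lerman \cite{SL} apply. If $\rho$ has stabilizer $H$, then $M$ is modeled near $[\rho]$ on the symplectic quotient at $0$ of the $H$-module $\Hp(\g_\rho)$; compare \cite{GHJW}. The points with the smallest stabilizers form a connected, open and dense subset $\Mo\subset M$. It is a real analytic symplectic manifold, and it carries the Liouville measure. Put $n=\dim\Mo$. We may assume $n>0$.

At a point of $\Mo$, the zero level set in the local model is fixed by $H$. This level set contains all vectors fixed by the identity component $H^0$. Therefore
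\begin{equation}\label{eq:tangent}
T_{[\rho]}\Mo=\Hp(\mf l_\rho),
\end{equation}
where $\mf l_\rho\subset\g_\rho$ is the flat subbundle fixed by $H^0$.

Let $\A$ be the algebra of functions on $\Mo$ given by invariant polynomials on $Z$. A finite set of generators embeds $\Mo$ into a Euclidean space as a semialgebraic analytic submanifold. We use the basic properties of semialgebraic sets \cite{BCR} without further comment.

\subsection{Squares of Dehn twists}
Let $\Gamma_2$ be the normal subgroup of $\Mod(\Sigma)$ generated by the squares $T_\gamma^2$ of all Dehn twists. Since $\kappa^2=1$, it is contained in $\Gamma$.

\begin{lemma}\label{lem:index}
The subgroup $\Gamma_2$ has finite index in $\Mod(\Sigma)$.
\end{lemma}

\begin{proof}
Boundary twists are central, so we may replace the boundary components by punctures and work with pure mapping class groups. For the sphere with three punctures the group is trivial. For closed surfaces of positive genus, the assertion is a theorem of Humphries \cite{Hu}.

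Now add one puncture at a time. Dehn twists lift along the map forgetting a puncture. By the Birman exact sequence \cite{FM}, it is therefore enough to show that the point pushing subgroup has finite image modulo squares of twists.

Pushing along a simple loop is a product of two commuting twists or inverse twists, so its image has order at most two. Generate the fundamental group by finitely many simple loops meeting only at the base point. For any two of them, $a$ and $b$, one of $ab$ and $ab^{-1}$ is again simple. Hence the images of the generators commute, and they generate a finite group.
\end{proof}

\section{Invariant hypersurfaces}\label{sec:hyp}

\subsection{Bending}
We recall Goldman's flows \cite{Go1}. Let $\gamma$ be an oriented simple closed curve in the interior of $\Sigma$. Join it to a base point by an arc not crossing it, so that $\rho(\gamma)\in K$ is defined.

If $u\in G$ commutes with $\rho(\gamma)$, we may cut the flat bundle along $\gamma$ and reglue it by $u$. The result $\rho^u\in Z$ is polynomial in $(\rho,u)$, and has the same holonomy along $\gamma$. With suitable sign conventions, bending by $u=\rho(\gamma)^2$ is the action of $T_\gamma^2$. For $[\rho]\in\Mo$, the derivative at $u=e$ is a map $b_\gamma\colon\g_{\rho(\gamma)}\to T_{[\rho]}\Mo$ satisfying
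\begin{equation}\label{eq:bend}
\omega(b_\gamma Y,v)=\int_\gamma Y\cdot v.
\end{equation}

Let $f$ be a $G$-invariant polynomial on $K$. Its gradient at $c$, translated to $\g$, lies in the center of the stabilizer algebra $\g_c$. Every element of this center is such a gradient. By \eqref{eq:bend}, the Hamiltonian flow of $f(\rho(\gamma))$ is bending by $\exp(t\nabla f(\rho(\gamma)))$. We call it a \emph{Goldman flow} along $\gamma$. It preserves stabilizers, so it is complete on $\Mo$. Its generator is a derivation of $\A$.

\begin{lemma}\label{lem:twist}
Let $\gamma$ be a simple closed curve.
\begin{enumerate}
\item[(a)] For $x\in\Mo$ outside a semialgebraic set of dimension less than $n$, the point $T_\gamma^2x$ is reached from $x$ by a Goldman flow along $\gamma$.
\item[(b)] A function in $L^\infty(\Mo)$ that is invariant under a non-zero power of $T_\gamma^2$ is invariant under all Goldman flows along $\gamma$.
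\end{enumerate}
\end{lemma}

\begin{proof}
Consider the open subset of $\Mo$ on which $\dim G_{\rho(\gamma)}$ is minimal. Its complement is semialgebraic, of dimension less than $n$. On a component $U$ of this subset we can write
\[\rho(\gamma)=g\exp(\xi)\nu g^{-1},\]
where $\xi$ is an analytic function on $U$ with values in a single open face $\sigma$. Decompose $\xi=\xi'+\xi''$ according to \eqref{eq:split}. Then $\xi''$ is constant, and \eqref{eq:bend} becomes
\[\omega(b_\gamma\Ad_gY,v)=Y\cdot d\xi'(v),\qquad Y\in\g_\sigma,\quad v\in TU.\]
Thus bending by $gag^{-1}$, for $a\in A_\sigma$, is a Hamiltonian torus action on $U$ with moment map $\xi'$. Its orbits are those of the Goldman flows along $\gamma$.

The same formula shows that $b_\gamma$ vanishes on $\Ad_g[\g_\sigma,\g_\sigma]$ throughout $U$. Hence bending by $g\exp(t\xi'')g^{-1}$ does not move the points of $U$. Since $\rho(\gamma)^2=g\exp(2\xi)g^{-1}$, we obtain
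\[T_\gamma^2x=\exp(2\xi'(x))\cdot x.\]
This proves (a).

Let $\chi\ne0$ be a weight of $A_\sigma$. The analytic function $\chi(\xi')$ is either constant on $U$ or irrational almost everywhere. If it is constant, the vector in $\mf a_\sigma$ dual to $\chi$ acts trivially, so $\chi$ is non-trivial on the stabilizer of every point. Consequently, for almost every $x$, no non-trivial character of $A_\sigma/\on{Stab}(x)$ sends $\exp(2\xi'(x))$ to a root of unity. Every non-zero power of $T_\gamma^2$ is then an ergodic translation of almost every $A_\sigma$-orbit. This gives (b).
\end{proof}

\subsection{An alternative}
By an \emph{invariant hypersurface} we mean a semialgebraic set $S\subset\Mo$ of dimension $n-1$ such that, for each $g\in\Gamma_2$, the sets $gS$ and $S$ agree outside a set of dimension at most $n-2$.

\begin{proposition}\label{prop:alt}
Suppose there is no invariant hypersurface. Then every subgroup $\Lambda\subset\Gamma$ containing a non-zero power of each Dehn twist acts ergodically on $\Mo$.
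\end{proposition}

\begin{proof}
Let $\mf L$ be the Lie algebra of vector fields generated by the Goldman flows along all simple closed curves. We call the orbits of the group generated by these flows \emph{leaves}. By the orbit theorem for analytic vector fields \cite{Su}, the leaf through $x$ is a connected immersed analytic submanifold with tangent space $\mf L(x)$. Moreover, some fixed finite composition of flows, applied to $x$ with variable times, covers a non-empty open subset of the leaf.

Suppose first that $\mf L(x)=T_x\Mo$ at some point. The set $Y$ where this fails is $\Gamma$-invariant. It is the zero set of a non-zero ideal of $\A$, so it is semialgebraic of dimension less than $n$. By hypothesis $\dim Y\le n-2$, and hence $\Mo\setminus Y$ is connected. By Lemma \ref{lem:twist}(b), a bounded $\Lambda$-invariant function is annihilated, as a distribution, by the generators of $\mf L$, and hence by $\mf L$. It is therefore constant almost everywhere.

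It remains to exclude the case that all leaves have dimension less than $n$. Let $I_x\subset\A$ be the ideal of functions vanishing on the leaf through $x$. We claim that $I_x\neq0$.

The condition that $u$ lie in the connected center of $G_c$ is semialgebraic in $(c,u)$, since the alcoves have finitely many faces. Bending by such a $u$ is realized by a Goldman flow. Thus the points obtained from $x$ by successive bendings of this kind, along a fixed finite sequence of curves, form a semialgebraic subset of the leaf. It has dimension less than $n$, so some non-zero $f\in\A$ vanishes on it. For a suitable sequence of curves it contains an open subset of the leaf. By analyticity $f\in I_x$, which proves the claim.

Again by analyticity,
\[I_x=\{f\in\A\mid (X_1\cdots X_jf)(x)=0\text{ for all }j\ge0\text{ and }X_1,\dots,X_j\in\mf L\}.\]
Write $\A$ as an increasing union of finite-dimensional subspaces $\A_d$. Then $I_x\cap\A_d$ is defined by linear equations whose coefficients are elements of $\A$, evaluated at $x$. As $\A$ is Noetherian, finitely many equations suffice. So $x\mapsto I_x\cap\A_d$ is a semialgebraic map to the union of the Grassmannians of $\A_d$, and it is constant on leaves.

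For some $d$, this map is analytic and different from the zero subspace on a non-empty open set. It is not constant there, since a non-zero element of $\A$ cannot vanish on an open set. Taking a coordinate, we obtain a semialgebraic function $F$ which is constant on leaves and has $dF\ne0$ on an open set.

By Lemma \ref{lem:twist}(a), for each $g\in\Gamma_2$ we have $F\circ g=F$ outside a semialgebraic set $Y_g$ of dimension less than $n$. For all but countably many $t$, the level set $F^{-1}(t)$ has dimension at most $n-1$ and meets every $Y_g$ in dimension at most $n-2$. For an interval of values $t$, it has dimension at least $n-1$. Thus some level set is an invariant hypersurface, contrary to the hypothesis.
\end{proof}

\section{The area of a hypersurface}\label{sec:area}

\subsection{Hodge norms}
Let $\T$ be the Teichm\"uller space of genus $h$ with $r$ punctures. A point $\tau\in\T$ identifies the interior of $\Sigma$ with the complement of $r$ points in a compact Riemann surface $X_\tau$.

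For a flat Euclidean bundle $\VV$, let $V_\tau(\VV)$ be the space of square integrable holomorphic $1$-forms with values in $\VV\otimes\C$. If $\varphi,\psi\in V_\tau(\VV)$, then $\varphi\cdot\psi$ is an integrable holomorphic quadratic differential, that is, a cotangent vector to $\T$. For a space $V$ of such forms, put
\[\Rad V=\{\varphi\in V\mid\varphi\cdot\psi=0\text{ for all }\psi\in V\}.\]
For an adjoint bundle, this is the common kernel of the quadratic Hitchin Hamiltonians. We need two standard facts.
\begin{enumerate}
\item[(H1)] Every class $v\in\Hp(\VV)$ has a unique square integrable harmonic representative, and
\[\Hp(\VV)\otimes\C=V_\tau(\VV)\oplus\overline{V_\tau(\VV)}.\]
The $L^2$-norm $\|v\|_\tau$ of this representative is at most that of any compactly supported representative. The Hodge star is a complex structure compatible with $\omega$ and this norm. See \cite{Zu,Ti}.
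\item[(H2)] The Lagrangian subspace $V_\tau(\VV)$ depends holomorphically on $\tau$. Up to a non-zero constant, its derivative along a Beltrami differential $\mu$ is the symmetric form $(\varphi,\psi)\mapsto\int\mu\,(\varphi\cdot\psi)$. This is Rauch's formula; for unitary coefficients see \cite[Section 5 and Appendix A]{LL}.
\end{enumerate}

\begin{lemma}\label{lem:hodge}
Let $t\mapsto\tau(t)$ be a holomorphic map from the unit disc to $\T$, with tangent vector $\mu$ at $0$. Let $0\ne v\in\Hp(\VV)$, and put $N(t)=\|v\|_{\tau(t)}$. Write $\partial=\partial/\partial t$.
\begin{enumerate}
\item[(a)] We have $N\,\dd N\ge3|\partial N|^2$.
\item[(b)] If $\dd N(0)=0$, then the component $\varphi\in V_{\tau(0)}(\VV)$ of $v$ satisfies $\int\mu\,(\varphi\cdot\psi)=0$ for all $\psi\in V_{\tau(0)}(\VV)$.
\item[(c)] On $|t|\le\frac12$, the derivatives of $N/N(0)$ of order at most two are bounded by absolute constants.
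\end{enumerate}
\end{lemma}

\begin{proof}
Use an orthonormal basis of $V_{\tau(0)}$ and its conjugate. Then $V_{\tau(t)}$ is the graph of a symmetric matrix $P(t)$, holomorphic in $t$, with $P(0)=0$ and $\|P\|<1$. Write
\[v=(z,\bar z)=(w,Pw)+(\bar P\bar w,\bar w).\]
Up to a fixed normalization, $N^2=|w|^2-|Pw|^2$. Since $\bar z-Pz=(1-P\bar P)\bar w$, this reads
\[N^2=(\bar z-Pz)^*(1-P\bar P)^{-1}(\bar z-Pz).\]
The Schwarz lemma and Cauchy's estimates now give (c).

With $B=P'(0)$, we have
\[N^2=|z|^2-2\on{Re}(z^\top P(t)z)+2|t|^2|Bz|^2+O(|t|^3).\]
Hence, at $t=0$,
\[
|\partial N|=\frac{|z^\top Bz|}{2|z|}\le\frac{|Bz|}2,\qquad
N\,\dd N=|Bz|^2-|\partial N|^2\ge\frac34|Bz|^2.
\]
This proves (a) at $0$, and any other point of the disc can be moved to $0$. It also shows that $\dd N(0)=0$ forces $Bz=0$, which is (b) by (H2).
\end{proof}

\subsection{Constancy of the area}
By \eqref{eq:tangent} and (H1), each $\tau$ defines a Riemannian metric on $\Mo$ whose volume form is the Liouville form.

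\begin{lemma}\label{lem:finite}
A semialgebraic subset of $\Mo$ of dimension $d$ has finite $d$-dimensional volume in this metric. In particular, the Liouville measure is finite.
\end{lemma}

\begin{proof}
Choose a semialgebraic section of $Z\to M$ over the subset. Its image is bounded and semialgebraic of dimension $d$, so it has finite Euclidean $d$-volume. It is therefore enough to bound the differential of the projection to $\Mo$.

A tangent vector to $Z$ is a cocycle on $\Pi$ vanishing on the boundary loops. Fix a triangulation of $\Sigma$ in which a collar of the boundary is a subcomplex. The cocycle is represented by a simplicial cocycle vanishing on the collar. As the holonomy is orthogonal, its values are bounded by a constant multiple of the Euclidean norm of the vector, uniformly in $\rho$. The associated Whitney form has compact support and obeys a bound of the same kind. Now apply (H1).
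\end{proof}

\begin{proposition}\label{prop:area}
Let $S$ be an invariant hypersurface, and let $\tau\in\T$. Then $\Rad V_\tau(\mf l_\rho)\ne0$ for almost every $[\rho]\in S$, with respect to $(n-1)$-dimensional measure.
\end{proposition}

\begin{proof}
We may discard the part of $S$ where it is not a smooth hypersurface. Let $A(\tau)$ be the area of $S$ in the metric defined by $\tau$. By Lemma \ref{lem:finite}, $0<A<\infty$. The function $A$ is $\Gamma_2$-invariant.

Choose a measurable field of non-zero conormal vectors $\omega(v_x,\cdot)$ along $S$. Dividing the Liouville density by this field gives a measure $m$ on $S$ which does not depend on $\tau$, and
\[A(\tau)=\int_S\|v_x\|_\tau\,dm(x).\]
Restrict to a holomorphic disc in $\T$, and write $N_x$ for the integrand. Lemma \ref{lem:hodge}(c) allows us to differentiate under the integral. By Lemma \ref{lem:hodge}(a) and the Cauchy--Schwarz inequality,
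\[3|\partial A|^2\le\Big(\int_S(N_x\,\dd N_x)^{1/2}\,dm\Big)^2\le A\,\dd A.\]
It follows that
\[\dd(-A^{-2})=2A^{-4}\big(A\,\dd A-3|\partial A|^2\big)\ge0.\]

So $-A^{-2}$ is a negative plurisubharmonic function on $\T$. By Lemma \ref{lem:index}, it descends to a finite cover of the moduli space of $r$-pointed curves. We may take this cover to be a smooth, connected quasi-projective variety. Being bounded above, the function extends plurisubharmonically to a smooth compactification. By the maximum principle it is constant.

Consequently $\int_S\dd N_x\,dm=0$ on every disc, and the integrand, being non-negative, vanishes almost everywhere. Apply Lemma \ref{lem:hodge}(b) to finitely many discs centered at $\tau$ whose tangent vectors span $T_\tau\T$. For almost every $x$, the holomorphic component of $v_x$ lies in the radical. It is non-zero because $v_x$ is real and non-zero.
\end{proof}

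\section{Ergodicity}\label{sec:erg}

\subsection{Parahoric torsors}
Fix $\tau\in\T$. Let $\G$ be the Bruhat--Tits group scheme over $X_\tau$ defined as follows. Away from the punctures it is the form of $G^\C$ twisted by $\eps$. At the $i$-th puncture it is the parahoric group of the face containing $\xi_i$. It depends on the $\xi_i$ only through these faces.

For a $\G$-torsor $E$, put
\[V(E)=H^0\big(X_\tau,(\ad E)^\vee\otimes\Omega^1\big).\]
Using the inner product, we view its elements as meromorphic $1$-forms with values in $\ad E$. We call $E$ \emph{non-degenerate} if $H^0(\ad E)=0$ and $\Rad V(E)=0$.

We use the elementary direction of the Mehta--Seshadri correspondence \cite{MS,BS}. Extending the flat bundle $\rho\in Z$ over the punctures, with residues given by the $\xi_i$, produces a $\G$-torsor $E_\rho$. The sheaf $\ad E_\rho$ consists of the holomorphic sections of $\g_\rho\otimes\C$ that are bounded near the punctures. Its global sections are the flat sections, and $V(E_\rho)=V_\tau(\g_\rho)$. The construction applies to holomorphic families of complex flat bundles with boundary holonomies $c_i$. Its derivative at $\rho$ is the projection
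\begin{equation}\label{eq:ks}
\Hp(\g_\rho)\otimes\C\to\big(\Hp(\g_\rho)\otimes\C\big)/V_\tau(\g_\rho)=H^1(\ad E_\rho).
\end{equation}

We also use a theorem of Heinloth \cite[Proposition 1 and Theorem 2]{He}: since the generic fiber of $\G$ is semisimple and simply connected, the $\G$-torsors form a smooth, connected algebraic stack.

\begin{lemma}\label{lem:codim}
Suppose that some $\G$-torsor on $X_\tau$ is non-degenerate. Let $\rho_x\in Z$ be an analytic family with finite stabilizers, parametrized by a manifold $U$, such that each map $T_xU\to\Hp(\g_{\rho_x})$ is onto. Then the points $x$ with $\Rad V_\tau(\g_{\rho_x})\ne0$ lie in a countable union of submanifolds of codimension at least two.
\end{lemma}

\begin{proof}
On the open substack where $H^0(\ad E)=0$, the spaces $V(E)$ form a vector bundle, and $\Rad V(E)\ne0$ is a closed algebraic condition. The stack is irreducible, so by hypothesis this condition defines a nowhere dense substack. In the miniversal deformation space of $E_{\rho_x}$ it therefore defines a complex analytic subset of positive codimension.

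Complexifying the family near $x$ gives an analytic map from a neighborhood of $x$ in $U$ to this deformation space. By (H1), the map \eqref{eq:ks} restricts to a real linear isomorphism on $\Hp(\g_{\rho_x})$. So the map from $U$ is a submersion near $x$, and the assertion follows.
\end{proof}

\subsection{Real curves}
Non-degenerate torsors will come from the following observation.

\begin{lemma}\label{lem:real}
Let $\iota$ be an anti-holomorphic involution of $X_\tau$ preserving the set of punctures. Suppose it lifts to a flat orthogonal involution of $\VV$ which is the identity over some arc of fixed points. Then $\Rad V_\tau(\VV)=0$.
\end{lemma}

\begin{proof}
The map $\varphi\mapsto\overline{\iota^*\varphi}$ is a conjugate linear involution of $V_\tau(\VV)$ preserving the radical. So the radical is spanned by fixed forms. Along the arc, a fixed form is $a(s)\,ds$, where $s$ is a real coordinate and $a$ takes values in the real bundle $\VV$. If $\varphi\cdot\varphi=0$, then $a=0$ on the arc, and hence $\varphi=0$.
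\end{proof}

\begin{proposition}\label{prop:exist}
Suppose that all $\xi_i$ are regular and $(h,r)\ne(0,3)$. Then for some $\tau\in\T$ there is a non-degenerate $\G$-torsor on $X_\tau$.
\end{proposition}

\begin{proof}
We are free to replace the classes by other regular classes. We may also replace the class of $\eps$ in $H^1(\Sigma;\kk)$ by its image under a mapping class.

Two non-trivial twists with the same boundary values are related in this way. If all boundary values are trivial, this is the transitivity of $\on{Sp}(2h,\Z/2)$ on non-zero vectors. Otherwise, pushing a twisted boundary component around a loop adds the Poincar\'e dual of that loop to $\eps$. Note also that the number of twisted boundary components is even.

Let $j\colon\on{SU}(2)\to G$ be the principal homomorphism defined by the Chevalley generators. Its image is fixed by $\kappa$. If $u\ne1$ is close to $1$, both $j(u)$ and $j(u)\kappa$ are regular. Under $\on{SU}(2)\times\kk$, the Lie algebra $\g$ is an orthogonal sum of real representations
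\begin{equation}\label{eq:summand}
U_m\otimes W,\qquad m\ge1,
\end{equation}
where $U_m$ is irreducible of dimension $2m+1$ and $W$ is a real character of $\kk$. Our examples will come from flat $\on{SU}(2)\times\kk$-bundles whose holonomy is dense in the first factor. The bundles associated with \eqref{eq:summand} then have no non-zero flat sections.

\smallskip
\noindent\emph{Case 1: $r$ is even.}
Let $Y$ be a closed disc with $h$ round holes and $r/2$ interior punctures, and let $X_\tau$ be its double. The fundamental group of the punctured domain is free of rank $h+r/2\ge2$, on loops around the holes and punctures. Send these generators to small non-trivial elements which generate a dense subgroup of $\on{SU}(2)$. Choose their $\kk$-components so that the doubled twist has the required boundary values, and is trivial exactly when the class of $\eps$ is. Now double the flat bundle. Lemma \ref{lem:real} applies to its adjoint bundle.

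\smallskip
\noindent\emph{Case 2: $r$ is odd and $h\ge1$.}
Use the same construction with $(r-1)/2$ interior punctures. Put the last puncture, an untwisted one, on the boundary circle of a hole. Trivialize the flat bundle over this punctured circle, and glue the two copies there by an element $R\in\on{SU}(2)$ with $R^2=-1$. Glue by the identity along the other circles.

If $a\in\on{SU}(2)$ is the holonomy around the hole, then the holonomy around the last puncture is conjugate to the commutator of $a$ and $R$. Take $a$ of infinite order, and the rotation axis of $R$ close to but different from that of $a$. The commutator is then small and non-trivial, and $a,R$ generate a dense subgroup. Since $R^2$ acts trivially on each $U_m$, interchanging the two copies is still an involution of the adjoint bundle. It is the identity over the outer circle, so Lemma \ref{lem:real} applies.

\smallskip
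\noindent\emph{Case 3: $h=0$ and $r\ge5$ is odd.}
Start with the torsor $E$ from Case 1 with $s=r-1$ punctures. We must add an untwisted puncture $p$. Let $\VV$ be the flat bundle associated with a summand \eqref{eq:summand}. Each boundary holonomy fixes at most a line in $\VV$, so the Euler characteristic gives
\[\dim_\C V_\tau(\VV)=\tfrac12\dim\Hp(\VV)\ge sm-(2m+1)=(s-2)m-1.\]

Let $\mathcal E$ be the sheaf of holomorphic sections of $\VV\otimes\C$ tending to zero at the $s$ punctures. By the maximum principle it has no non-zero global sections. So it is a sum of line bundles of negative degree on $\mathbb P^1$. The sheaf of square integrable forms is $\mathcal E(s-2)$, and each of its summands has at most $s-2$ independent sections. Since $s\ge4$, at least $m$ summands have non-negative degree. Hence the values of $V_\tau(\VV)$ at $p$ span a space of dimension at least $m$. Its orthogonal complement $Q$ in $\VV_p\otimes\C$ has dimension at most $m+1$.

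Identify $\VV_p\otimes\C$ with the binary forms of degree $2m$. Through $j$, a point $y\in\mathbb P^1$ determines a Borel subalgebra of $(\ad E)_p$. Its nilradical $\mf n_y$ is the sum, over the summands \eqref{eq:summand}, of the spaces of forms vanishing to order at least $m+1$ at $y$. Such a space meets $Q$ trivially unless $y$ is a zero of the Wronskian of $Q$. Choose $y$ outside these finitely many zeros, for all summands.

The corresponding reduction of $E$ at $p$ is a $\G$-torsor $E'$, with $H^0(\ad E')=0$. The forms in $V(E')$ may have a simple pole at $p$, with residue in $\mf n_y$. If $\varphi\in\Rad V(E')$, its residue is orthogonal to the values of $V(E)$ at $p$, and so it vanishes. Then $\varphi\in\Rad V(E)=0$.
\end{proof}

We can now combine the three steps.

\begin{proof}[Proof of Theorem \ref{th:main}]
The space $M\times M$ is the moduli space for $G\times G$ with the product classes, which are again regular. So it suffices to prove ergodicity. By Proposition \ref{prop:alt}, we must exclude an invariant hypersurface $S$.

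Choose a point at which $S$ is a smooth hypersurface. On a small neighborhood $U\subset\Mo$ of it, choose analytic representatives $\rho_x\in Z$ with a constant stabilizer $H$. Since $H$ embeds in the stabilizer of a regular boundary holonomy, $H^0$ is a torus. Its centralizer $L$ in $G$ is therefore connected. The holonomy lies in the centralizer of $H^0$ in $K$, which contains $L$ with index at most two.

Decompose $\mf l_{\rho_x}=\mf z_x\oplus\mf l'_x$ into its center and derived algebra. These are orthogonal flat subbundles, so the radical splits accordingly. The monodromy of $\mf z_x$ factors through $\kk$. Hence $\mf z_x$ is an orthogonal sum of flat real line bundles. A non-zero form with values in a line bundle has non-zero square, so $\Rad V_\tau(\mf z_x)=0$ for all $\tau$.

Let $G'$ be the simply connected group with Lie algebra $[\mf l,\mf l]$. The outer monodromy of $\mf l'_x$ lies in a group generated by a diagram automorphism $\kappa'$ with $\kappa'^2=1$. Since $\pi_1(\Sigma)$ is free, the $\mf l'_x$ are the adjoint bundles of an analytic family of flat $G'\rtimes\langle\kappa'\rangle$-bundles with constant boundary classes. This family has three properties.
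\begin{itemize}
\item A regular boundary class for $G$ gives a regular class for $G'$, because the fixed subalgebra remains abelian.
\item The stabilizers are finite, because a flat section of $\mf l'_x$ lies in the Lie algebra of $H$, which is central in $\mf l$.
\item The derivative $T_xU\to\Hp(\mf l'_x)$ is onto, by \eqref{eq:tangent}.
\end{itemize}

Choose $\tau$ by Proposition \ref{prop:exist}, applied to $G'$. By Lemma \ref{lem:codim}, we have $\Rad V_\tau(\mf l_{\rho_x})=0$ outside a subset of $U$ of $(n-1)$-dimensional measure zero. This contradicts Proposition \ref{prop:area}.
\end{proof}

\begin{remark}\label{rem:test}
Sections \ref{sec:hyp} and \ref{sec:area} make no assumption on the classes. So for arbitrary classes, the action is ergodic provided that $M$ has a point with finite stabilizer and that one $\G$-torsor, on one curve $X_\tau$, is non-degenerate.
\end{remark}

\section{An example}\label{sec:example}

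For the spaces \eqref{eq:horn}, non-degeneracy can be checked by linear algebra. This lets us admit singular classes. Let $h=0$ and $\kappa=1$. For $\xi$ in the alcove, define subspaces of $\g^\C$ by
\[\mf u_\xi=\bigoplus_{\alpha(\xi)>0}\g_\alpha,\qquad \mf w_\xi=\bigoplus_{\alpha(\xi)=1}\g_\alpha.\]
If $\xi$ is regular, then $\mf u_\xi$ is the nilradical of a Borel subalgebra and $\mf w_\xi=0$.

The parahoric Lie algebra at $\xi$ is spanned by the $\g_\alpha z^k$ with $\alpha(\xi)+k\ge0$, where $\alpha$ is a root or zero. Its dual lattice is given by $\alpha(\xi)+k>-1$.

Choose distinct points $z_i\in\C$ and elements $k_i\in G^\C$. Let $E$ be the torsor that is trivial away from the $z_i$, with its parahoric structure at $z_i$ conjugated by $k_i$. Put $\mf u_i=\Ad_{k_i}\mf u_{\xi_i}$ and $\mf w_i=\Ad_{k_i}\mf w_{\xi_i}$. Then $V(E)$ consists of the forms
\[\varphi=\sum_i\frac{A_i\,dz}{z-z_i},\qquad A_i\in\mf u_i,\]
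that satisfy
\begin{equation}\label{eq:constraints}
\sum_iA_i=0,\qquad \sum_{j\ne i}\frac{A_j}{z_i-z_j}\perp\mf w_i\quad(i=1,\dots,r).
\end{equation}
Thus $V(E)$ is the kernel of a linear map
\[\Psi\colon\bigoplus_i\mf u_i\to\g^\C\oplus\bigoplus_i\mf w_i^*.\]
By Serre duality, $\Psi$ is onto if and only if $H^0(\ad E)=0$.

The proof of the next result lets two points collide. This is the limit in which Gaudin Hamiltonians become bending Hamiltonians \cite{CFR}.

\begin{proposition}\label{prop:four}
For generic $(z_i,k_i)$ the following hold.
\begin{enumerate}
\item[(a)] If at least three $\xi_i$ are regular, then $\Psi$ is onto.
\item[(b)] If at least four $\xi_i$ are regular, then $E$ is non-degenerate.
\end{enumerate}
\end{proposition}

\begin{proof}
Both conclusions are Zariski open conditions on an irreducible parameter space, so it is enough to find one example of each. List the regular classes first, and use induction on $r$.

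For (a) with $r=3$, the orthogonal complement of the image is an intersection of three generic Borel subalgebras. This is zero, since a maximal torus acts on the flag variety with finite generic stabilizer.

For (b) with $r=4$, choose maximal abelian subalgebras $\mf t,\mf t'\subset\g$ with $\mf t\cap\mf t'=0$. Let $\mf u_1$ and $\mf u_3$ be nilradicals of Borel subalgebras containing $\mf t$ and $\mf t'$. Put
\[\mf u_2=\bar{\mf u}_1,\qquad \mf u_4=\bar{\mf u}_3,\qquad z_2=\bar z_1,\qquad z_4=\bar z_3.\]
Then $\sum\mf u_i=\g^\C$. The involution $\varphi(z)\mapsto\overline{\varphi(\bar z)}$ preserves $V(E)$, and its fixed forms are $\g$-valued on the real axis. As in Lemma \ref{lem:real}, the radical is zero.

For the inductive step, let $\xi=\xi_r$ be arbitrary. Choose a generic interior point $\eta$ of the alcove, and set
\[\Delta=\{\alpha>0\mid\alpha(\xi)=0\}\cup\{\alpha\mid\alpha(\xi)=-1\}.\]
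Every root in $\Delta$ is negative on $\xi-\eta$. Let $\mf n^-$ be the sum of the negative root spaces, and put
\[
\mf m=(\mf n^-\cap\mf w_\xi^\perp)\oplus\mf u_\xi=\bigoplus_{\alpha\notin\Delta}\g_\alpha,
\qquad
\mf n'=\bigoplus_{\alpha(\xi-\eta)>0}\g_\alpha,
\]
where the sums run over roots. Then $\mf n'$ is the nilradical of a Borel subalgebra, and
\begin{equation}\label{eq:incl}
\mf m\cap\mf m^\perp=\bigoplus_{\alpha\in\Delta}\g_{-\alpha}\ \subset\ \mf n'\ \subset\ \mf m.
\end{equation}

Take generic data for the first $r-1$ points, conjugated so that $\mf u_1=\mf n'$. Call these the old data. To define new data, replace $\mf u_1$ by $\mf n^-$, and add the point $z_r=z_1+t$ with $k_r=e$. After multiplying the last condition in \eqref{eq:constraints} by $t$, we obtain maps $\Psi_t$ that extend to $t=0$.

At $t=0$, the last condition is $A_1\perp\mf w_\xi$, and the map $\mf n^-\to\mf w_\xi^*$ is onto. The pairs $(A_1,A_r)$ satisfying this condition correspond bijectively to the elements $R=A_1+A_r$ of $\mf m$. The remaining conditions are the old ones, with $R$ as the residue at $z_1$. Since $\mf n'\subset\mf m$, the map $\Psi_0$ is onto. So is $\Psi_t$ for small $t$, which proves (a).

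For (b), we may assume that the old data are non-degenerate, and that the conclusion of (a) holds for the points $2,\dots,r-1$. Then $R\colon\ker\Psi_0\to\mf m$ is onto. The spaces $\ker\Psi_t$ form a vector bundle near $t=0$. On it, consider the bilinear forms
\[
(\varphi\cdot\varphi')(z)\quad\text{for $z$ away from the punctures},\qquad
t\on{Res}_{z=z_r}\frac{\varphi\cdot\varphi'}{dz}.
\]
They extend to $t=0$. As $\mf n^-$ and $\mf u_\xi$ are isotropic, the last one tends to
\[A_r\cdot A_1'+A_1\cdot A_r'=R\cdot R'.\]

An element of their common kernel at $t=0$ therefore has $R\in\mf m\cap\mf m^\perp$. By \eqref{eq:incl}, it belongs to the old space of forms, which is a subspace of $\ker\Psi_0$. It then lies in the old radical, and so it is zero. Hence the common kernel is zero for small $t\ne0$ as well, which proves (b).
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:horn}]
Follow the proof of Theorem \ref{th:main}, with $\kappa=1$. The hypothesis is inherited by $G\times G$. Since one of the classes is regular, $H^0$ is again a torus. The holonomy lies in the connected group $L$, so the family for $G'$ is untwisted, and four of its classes are regular. Now use Proposition \ref{prop:four}(b) in place of Proposition \ref{prop:exist}.
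\end{proof}

\end{document}
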